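\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{mathptmx}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\cc}{\mathcal}
\newcommand{\DM}{DM^{\mathrm{eff}}}
\newcommand{\et}{\mathrm{\acute et}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On the motivic spectral sequence for division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

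\begin{abstract}
The $K$-theory of a central simple algebra $A$ over a field $F$ is the
abutment of a spectral sequence which starts from motivic cohomology
twisted by $A$. We prove that the twisted groups equal the ordinary
ones in all weights $n\geq\cd F-1$, whatever the index of $A$. It
follows that $K_m(A)\cong K_m(F)$ for all $m\geq1$ over fields of
cohomological dimension two, and that the Quillen--Lichtenbaum
conjecture holds for coherent noncommutative algebras in that
dimension. These statements are local at a prime invertible in $F$. We
also compute the twisted groups over all number fields.
\end{abstract}

\maketitle
\thispagestyle{empty}\pagestyle{plain}

\section{Introduction}

The $K$-groups of a field $F$ are tied to its motivic cohomology by a
spectral sequence
   $$E_2^{pq}=H^{p-q}(F,\Z(-q))\Longrightarrow K_{-p-q}(F).$$
It can be obtained from algebraic cycles~\cite{BL,FS}, from commuting
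automorphisms~\cite{Gr} or from the slice tower~\cite{V0}. By theorems
of Levine~\cite{Le} and of Garkusha and Panin~\cite{GP}, the three
constructions agree over perfect fields. Much of its value comes from
the norm residue theorem, which expresses the $E_2$-term with finite
coefficients through Galois cohomology and so yields the
Quillen--Lichtenbaum conjecture.

The last two constructions also make sense for noncommutative rings.
For a central simple $F$-algebra $A$, Kahn and Levine~\cite{KL}
identified the slices and obtained a spectral sequence
   \begin{equation}\label{ss}
   E_2^{pq}=H^{p-q}(F,\Z_A(-q))\Longrightarrow K_{-p-q}(A).
   \end{equation}
Here $\Z_A\subset\Z$ is the sheaf whose value on a field $E$ is
generated by the index of $A_E$. This time the $E_2$-term is not known
in general. To compute it one has to understand the {\it reduced norm}
   \begin{equation}\label{nrd}
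   \Nrd:H^p(F,\Z_A(n))\to H^p(F,\Z(n))
   \end{equation}
induced by the inclusion. The earlier results closest to ours are of
three kinds:

\begin{itemize}
\item[(RN1)] for algebras of square-free index, Kahn and
Levine~\cite{KL} describe~\eqref{nrd} in all weights;

\item[(RN2)] for algebras of any index over a perfect field of
cohomological dimension two, the reduced norm on $K_1$ is surjective by
Suslin~\cite{S2} and injective by Yanchevskii~\cite{Y};

\item[(RN3)] for algebras of any index over a local field, the higher
$K$-groups were compared with those of the centre by
Suslin--Yufryakov~\cite{SY} and by
Hesselholt--Larsen--Lindenstrauss~\cite{HLL}; the conjecture of
Merkurjev and Suslin on the reduced norm for $K_2$ over local and
global fields was proved recently by Matsukawa~\cite{Ma}.
\end{itemize}

Our main result is that {\it for every algebra $A$ and every prime
$\ell\ne\chr F$, the map~\eqref{nrd} is an $\ell$-local isomorphism in
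all degrees $p$ as soon as $n\geq\cd_\ell F-1$} (Theorem~\ref{main}).
The bound does not involve the index and cannot be lowered.

If $\cd_\ell F\leq2$, this determines the whole spectral
sequence~\eqref{ss}, and we obtain
   $$K_m(A)_{(\ell)}\cong K_m(F)_{(\ell)}\qquad\text{for all }m\geq1$$
(Theorem~\ref{kgroups}). This applies, for instance, to every division
algebra over the function field of a complex surface. Over totally
imaginary number fields the isomorphism is integral and canonical
(Corollary~\ref{imaginary}). We then prove the Quillen--Lichtenbaum
conjecture for the $G$-theory of coherent algebras over schemes whose
residue fields have cohomological dimension at most two
(Theorem~\ref{ql}). Over a field of dimension $c\geq2$ we show that
$K$-theory surjects onto \'etale $K$-theory in degrees $\geq2c-3$, again
independently of the algebra (Theorem~\ref{surj}). Finally, we compute
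the $E_2$-term of~\eqref{ss} over number fields with real places
(Theorem~\ref{real}).

The idea of splitting a Brauer class one cyclic algebra at a time is
taken from Suslin's proof of (RN2), and the case of prime index is
supplied by (RN1). To reach all cohomological degrees we pass to all
points of the Severi--Brauer variety of a cyclic algebra, and not only
to the closed ones. At such a point the weight grows by the dimension
of the point, and the cohomological dimension grows by no more. So
vanishing in the range $n\geq\cd_\ell F-1$ defines a tensor ideal of
motives, and this makes an induction possible.

Two limits of the results should be stated. For $c\geq3$ we obtain only
the surjective half of a Quillen--Lichtenbaum statement. Suslin's
conjecture~\cite{S4} that $SK_1(A)=0$ in cohomological dimension three
concerns the first weight outside our range, and it is not proved here.

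In what follows $\ell$ is a fixed prime, all fields have characteristic
different from $\ell$, and $k$ denotes a perfect field. Groups, spectra
and motives are localized at $\ell$ unless a statement is said to be
integral.

\section{Preliminaries}

We fix notation for motives and record the theorems of Kahn--Levine and
of Rost--Voevodsky in the form in which they are used.

\subsection{Effective motives}

Let $\DM(k)$ be the stable $\infty$-category of unbounded effective
motives over $k$ (see~\cite{MVW,CD}), and put $\G=\Z(1)[1]$. We index
the homotopy $t$-structure homologically. Its connective objects form
the smallest class that contains the motives $M(X)$ of smooth
$k$-varieties and is closed under colimits and extensions. This class
is closed under tensor products and contains $\G$.

A field extension $E$ of $k$ is a filtered union of smooth $k$-algebras
$R$. For $N\in\DM(k)$ and $n\geq0$ set
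   $$\Gamma_n(E,N)=\colim_R\,R\Gamma(\mathrm{Spec}\,R,N\otimes\G^{\otimes n}).$$
Thus $H^p(E,N(n))=H_{n-p}\Gamma_n(E,N)$. The following properties are
standard.

\begin{itemize}
\item[($\Gamma$1)] The functor $\Gamma_n(E,-)$ preserves colimits, and
$\Gamma_n(E,N\otimes\G)=\Gamma_{n+1}(E,N)$.
\item[($\Gamma$2)] If $N$ is connective, then so is $\Gamma_n(E,N)$.
\item[($\Gamma$3)] If $k\subset k'\subset E$ with $k'$ perfect, then
$\Gamma_n(E,N)=\Gamma_n(E,N_{k'})$. Pullback to $k'$ preserves
connective objects.
\item[($\Gamma$4)] If $E'/E$ is finite of degree prime to $\ell$, or
purely inseparable, then $\Gamma_n(E,N)\to\Gamma_n(E',N)$ is injective
on homology.
\end{itemize}
The last property comes from transfers.

\begin{lem}\label{filtr}
Let $X$ be a smooth projective $k$-scheme of pure dimension $d$. Then
$\Gamma_n(E,N\otimes M(X))$ has a finite filtration, natural in $N$,
with graded pieces
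   $$\bigoplus_{x\in(X_E)_{(j)}}\Gamma_{n+j}(E(x),N)[j],\qquad0\leq j\leq d.$$
Here $(X_E)_{(j)}$ is the set of points whose closure has dimension $j$.
\end{lem}

\begin{proof}
After inverting $\G$, the motive $M(X)$ is dualizable with dual
$M(X)(-d)[-2d]$. By the cancellation theorem~\cite{V1} it follows that
   $$\Gamma_n(E,N\otimes M(X))\simeq R\Gamma(X_E,N\otimes\G^{\otimes n+d})[d],$$
where $X_E$ is regarded as a limit of smooth $k$-schemes. Filter the
right hand side by codimension of support. By purity and cancellation,
the cohomology of $N\otimes\G^{\otimes n+d}$ with support at a point $x$
of codimension $d-j$ is $\Gamma_{n+j}(E(x),N)[j-d]$.
\end{proof}

\subsection{Twisted motivic cohomology}

Let $A$ be a central simple $k$-algebra. Write $K^A$ for the presheaf
of spectra $U\mapsto K(A\otimes\cc O_U)$ on smooth $k$-schemes. The
Nisnevich sheaf $\Z_A$ associated with $\pi_0K^A$ is a homotopy
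invariant subsheaf with transfers of $\Z$, and
$\Z_A(E)=\ind(A_E)\Z$ for a field $E$. Its formation commutes with
extension of the perfect field $k$. We put
   $$\Z_A(n)=\Z_A\otimes\Z(n),\qquad B_A=\Z/\Z_A.$$
The motive $B_A$ is connective, and $\Gamma_n(E,B_A)$ is, up to a shift,
the cone of the reduced norm~\eqref{nrd} over $E$. For an algebra over
an imperfect field, twisted motivic cohomology will mean that of its
extension to the perfect closure. This does not change the $K$-groups
(Lemma~\ref{insep}).

\begin{thm}[Kahn--Levine~\cite{KL}]\label{kl}
\leavevmode
\begin{itemize}
\item[(a)] The slice tower $\cdots\to f_1K^A\to f_0K^A=K^A$ has layers
$\Z_A(n)[2n]$. For a field $E$ the spectrum $f_nK^A(E)$ is
$n$-connective. The tower gives the strongly convergent spectral
sequence~\eqref{ss}.
\item[(b)] Suppose that $A$ has degree $\ell$. Then
$\Nrd:H^p(k,\Z_A(n))\to H^p(k,\Z(n))$ is bijective for $p\ne n$. For
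$p=n$ it is injective, and its cokernel embeds in
$H^{n+2}_\et(k,\mu_\ell^{\otimes n+1})$.
\end{itemize}
\end{thm}

Part (b) is proved in~\cite{KL} under the Beilinson--Lichtenbaum
conjecture. That conjecture is now part of the following theorem.

\begin{thm}[Rost--Voevodsky~\cite{V2,HW}]\label{rv}
For any field $E$, the group $H^p(E,\Z/\ell^\nu(n))$ is canonically
isomorphic to $H^p_\et(E,\mu_{\ell^\nu}^{\otimes n})$ for $p\leq n$, and
it vanishes for $p>n$.
\end{thm}

In particular, if $E$ contains a primitive $\ell$th root of unity, then
every $\ell$-torsion element of $\Br(E)$ is a sum of classes of cyclic
algebras of degree $\ell$. This case is the theorem of Merkurjev and
Suslin~\cite{MS}.

\section{Connectivity in high weights}\label{conn}

We attach to a motive a number that only sees its values in high
weights, and we study how this number behaves under tensor products.

\begin{defs}
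A pair $(E,n)$ consisting of a field and an integer $n\geq0$ is {\it
admissible} if $\cd_\ell E\leq n+1$. For $N\in\DM(k)$, let
$h(N)\in\Z\cup\{\pm\infty\}$ be the supremum of the integers $i$ such
that $\Gamma_n(E,N)$ is $i$-connective for all admissible pairs with
$E\supset k$. We call $N$ {\it negligible} if $h(N)=+\infty$, that is,
if all these complexes vanish.
\end{defs}

The usual bound for the cohomological dimension of a field extension
gives the following.

\begin{itemize}
\item[(Adm)] If $(E,n)$ is admissible and $E'/E$ has transcendence
degree at most $j$, then $(E',n+j)$ is admissible.
\end{itemize}

By ($\Gamma$1), the condition $h\geq i$ is stable under colimits,
extensions and retracts. We have $h(N[1])=h(N)+1$, and $h(N)\geq0$ for
connective $N$.

\begin{prop}\label{tensor}
If $P\in\DM(k)$ is connective, then $h(N\otimes P)\geq h(N)$ for every
$N\in\DM(k)$.
\end{prop}

\begin{proof}
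Let $\cc C$ be the class of objects $P$ for which the inequality holds
for all $N$. It is closed under colimits, extensions, retracts and
tensor products. It contains $\G$ by ($\Gamma$1) and (Adm). It contains
the motives of smooth projective varieties by Lemma~\ref{filtr} and
(Adm). We have to show that $M(X)\in\cc C$ for every smooth connected
$X$. We use induction on $\dim X$ together with Gabber's alterations,
in the manner of Bondarko~\cite{Bo}.

Let $U\subset X$ be a dense open subset and let $D$ be the cone of
$M(U)\to M(X)$. Since $k$ is perfect, $X\setminus U$ can be stratified
by smooth connected subvarieties $Z$, of codimensions $c\geq1$. By the
Gysin triangles, $D$ is an iterated extension of the objects
$M(Z)\otimes\G^{\otimes c}[c]$. Hence $D[-1]\in\cc C$ by induction. The
triangle $D[-1]\to M(U)\to M(X)$ now shows that $M(U)\in\cc C$ if and
only if $M(X)\in\cc C$.

By Gabber's theorem~\cite{IT}, we can choose $U$ so that there is a
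finite flat morphism $U'\to U$ of degree prime to $\ell$, with $U'$
dense and open in a smooth projective variety. The previous paragraph
gives $M(U')\in\cc C$. The transpose of $U'\to U$ exhibits $M(U)$ as a
retract of $M(U')$. So $M(U)$, and with it $M(X)$, lies in $\cc C$.
\end{proof}

\begin{lem}\label{prime}
If $D$ is a central simple $k$-algebra of degree $\ell$, then $B_D$ is
negligible.
\end{lem}

\begin{proof}
Let $(E,n)$ be admissible. By ($\Gamma$4) we may assume that $E$ is
perfect. By ($\Gamma$3) and Theorem~\ref{kl}(b), the complex
$\Gamma_n(E,B_D)$ is concentrated in degree zero, and its homology
embeds in $H^{n+2}_\et(E,\mu_\ell^{\otimes n+1})=0$.
\end{proof}

The next proposition is the step that will be iterated.

\begin{prop}\label{step}
Let $Y$ be the Severi--Brauer variety of a central simple $k$-algebra
$D$ of degree $\ell$, and let $N\in\DM(k)$ be connective. If
$N\otimes M(Y)$ is negligible, then $N$ is negligible.
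\end{prop}

\begin{proof}
Let $C$ be the cone of $M(Y)\to\Z$. It is connective. Over a field $E$,
the image of $H_0M(Y)\to\Z$ is generated by the degrees of the closed
points of $Y_E$, so it equals $\ind(D_E)\Z$. Homotopy invariant sheaves
with transfers can be compared on fields, and therefore $H_0C=B_D$.
Consider the triangles
   $$N\otimes M(Y)\to N\to N\otimes C,\qquad
     N\otimes\tau_{\geq1}C\to N\otimes C\to N\otimes B_D.$$
The object $N\otimes M(Y)$ is negligible by assumption. Since $N$ is
connective, Proposition~\ref{tensor} and Lemma~\ref{prime} give
$h(N\otimes B_D)\geq h(B_D)=+\infty$. Hence
   $$h(N)\geq h(N\otimes C)\geq h(N\otimes\tau_{\geq1}C)\geq h(N)+1,$$
where the last inequality is Proposition~\ref{tensor} applied to
$(\tau_{\geq1}C)[-1]$. As $h(N)\ne-\infty$, we conclude that
$h(N)=+\infty$.
\end{proof}

\section{Motives split by a Brauer class}

We now pass from algebras of prime degree to arbitrary ones. The
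induction requires a statement about general connective motives.

\begin{thm}\label{vanish}
Let $\alpha\in\Br(k)$ have $\ell$-power order and let $N\in\DM(k)$ be
connective. Suppose that $\Gamma_n(E,N)=0$ for every admissible pair
$(E,n)$ such that $\alpha_E=0$. Then $N$ is negligible.
\end{thm}

\begin{proof}
The hypothesis is preserved by extension of the perfect field $k$.
Adjoining a primitive $\ell$th root of unity is an extension of degree
prime to $\ell$. So by ($\Gamma$3) and ($\Gamma$4) we may assume that
$k$ contains such a root.

Choose $a\geq1$ with $\ell^a\alpha=0$, and write
   $$\ell^{a-1}\alpha=[D_1]+\cdots+[D_m]$$
with cyclic algebras $D_i$ of degree $\ell$. We use induction on
$(a,m)$ in the lexicographic order, for all $k$, $\alpha$ and $N$
simultaneously. If $m=0$ and $a=1$, then $\alpha=0$ and the conclusion
is the hypothesis. If $m=0$ and $a>1$, then $a$ can be replaced by
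$a-1$.

Suppose that $m>0$, and let $Y$ be the Severi--Brauer variety of $D_m$.
Let $(E,n)$ be admissible, let $y\in(Y_E)_{(j)}$, and let $k'$ be the
perfect closure of $E(y)$. The field $k'$ splits $D_m$, so
$\ell^{a-1}\alpha_{k'}$ is a sum of $m-1$ classes of cyclic algebras of
degree $\ell$. By induction $N_{k'}$ is negligible. The pair $(k',n+j)$
is admissible by (Adm), and hence $\Gamma_{n+j}(k',N)=0$. By
($\Gamma$4) we get $\Gamma_{n+j}(E(y),N)=0$.

This holds for all $y$, so Lemma~\ref{filtr} shows that $N\otimes M(Y)$
is negligible. Proposition~\ref{step} finishes the proof.
\end{proof}

\begin{thm}\label{main}
Let $A$ be a central simple algebra over a field $F$, and let $n\geq0$
satisfy $\cd_\ell F\leq n+1$. Then
   $$\Nrd:H^p(F,\Z_A(n))\to H^p(F,\Z(n))$$
is an isomorphism for every $p\in\Z$. In particular,
   $$H^p(F,\Z_A(n)/\ell^\nu)\cong H^p_\et(F,\mu_{\ell^\nu}^{\otimes n})
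     \qquad\text{for }p\leq n.$$
\end{thm}

\begin{proof}
We may assume that $F$ is perfect. Let $\alpha$ be the $\ell$-primary
component of $[A]$. Over a perfect field that splits $\alpha$, the
index of $A$ is prime to $\ell$ and the motive $B_A$ is zero. By
($\Gamma$3) and ($\Gamma$4), Theorem~\ref{vanish} applies to $N=B_A$,
and it gives $\Gamma_n(F,B_A)=0$. The last assertion follows from
Theorem~\ref{rv}.
\end{proof}

\begin{rem}
The bound is sharp in every weight. Let $D$ be a division algebra of
degree $\ell$ over a $p$-adic field $L$ with $p\ne\ell$, and let
$F=L((t_1))\cdots((t_n))$. Then $\cd_\ell F=n+2$. The symbol
$\{t_1,\ldots,t_n\}$ is not a reduced norm, because its iterated
residue $1$ does not lie in $\Z_D(L)=\ell\Z$.
\end{rem}

Theorem~\ref{vanish} also computes zero-cycles with coefficients. For a
projective $F$-variety $X$, put
   $$A_0(X,K^M_n)=\mathrm{Coker}\Bigl(\bigoplus_{x\in X_{(1)}}K^M_{n+1}(F(x))
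     \to\bigoplus_{x\in X_{(0)}}K^M_n(F(x))\Bigr).$$
The surjectivity in the next corollary is known, even for general
homogeneous spaces~\cite{ILA}. The new point is injectivity.

\begin{cor}
Let $X$ be any Severi--Brauer variety over a perfect field $F$ with
$\cd_\ell F\leq n+1$. Then the norm $A_0(X,K^M_n)\to K^M_n(F)$ is an
isomorphism.
\end{cor}

\begin{proof}
Let $\cc X$ be the \v Cech simplicial scheme of $X$. The cone of
$M(\cc X)\to\Z$ is connective, and it vanishes over every perfect field
over which $X$ has a point. By ($\Gamma$4), Theorem~\ref{vanish} applies
to it with $\alpha$ the $\ell$-primary component of the class of $X$.
Hence $H_0\Gamma_n(F,M(\cc X))=K^M_n(F)$.

The left hand side is the coequalizer of the two projections from
$H_0\Gamma_n(F,M(X\times X))$ to $H_0\Gamma_n(F,M(X))$. Since
$X\times X\to X$ is a projective bundle, its diagonal section induces
an isomorphism on $H_0\Gamma_n$. So the two projections agree. Finally,
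$H_0\Gamma_n(F,M(X))=A_0(X,K^M_n)$ by Lemma~\ref{filtr}.
\end{proof}

\section{Comparing the $K$-groups of an algebra and of its centre}

For $m=1,2$ there is a reduced norm $K_m(A)\to K_m(F)$. In degree two
it is due to Suslin~\cite{S3}. It is compatible with field extensions,
and for split algebras it is the Morita isomorphism. The spectral
sequence~\eqref{ss} provides an edge map $H^m(F,\Z_A(m))\to K_m(A)$.

\begin{lem}\label{edge}
For $m=1,2$, the composite $H^m(F,\Z_A(m))\to K_m(A)\to K_m(F)$ is the
map~\eqref{nrd}, up to sign.
\end{lem}

\begin{proof}
Both maps are compatible with field extensions, and they agree up to
sign over a splitting field. Let $X$ be the Severi--Brauer variety of
$A$. Then $F$ is algebraically closed in the splitting field $F(X)$, so
$K_m(F)\to K_m(F(X))$ is injective for $m\leq2$ by~\cite{S3}.
\end{proof}

We also use Adams operations. For an integer $u\geq2$ prime to $\ell$,
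the operation $\psi^u$ of~\cite{Ri} acts on the slice tower of $K$. On
the $n$th layer it is multiplication by $u^n$.

\begin{thm}\label{kgroups}
Let $A$ be a central simple algebra over a field $F$.
\begin{itemize}
\item[(a)] Suppose that $\cd_\ell F\leq2$. Then~\eqref{ss} degenerates
at $E_2$, and for every $m\geq1$ there are isomorphisms
   $$K_m(A)\cong\bigoplus_{n=1}^mH^{2n-m}(F,\Z(n))\cong K_m(F).$$
For $m=1,2$ the reduced norm $K_m(A)\to K_m(F)$ is an isomorphism.
\item[(b)] Suppose that $\cd_\ell F\leq3$. Then the reduced norm
$K_2(A)\to K_2(F)$ is split surjective.
\end{itemize}
\end{thm}

\begin{proof}
By Lemma~\ref{insep} we may assume that $F$ is perfect. Part (b) follows
from Lemma~\ref{edge} and Theorem~\ref{main} with $n=2$.

Assume now that $\cd_\ell F\leq2$, and write $H^p(n)=H^p(F,\Z(n))$. By
Theorem~\ref{main}, the part of weight $n\geq1$ of the $E_2$-term
of~\eqref{ss} consists of the groups $H^p(n)$. The part of weight zero
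is $K_0(A)$, which supports no differentials. Since $H^p(1)=0$ for
$p\ne1$, the edge maps are isomorphisms for $m=1,2$. Lemma~\ref{edge}
then gives the assertion on reduced norms.

The differential $d_r$ goes from degree $p$ and weight $n$ to degree
$p+2r-1$ and weight $n+r-1$. For $A=F$ it commutes with $\psi^u$, so it
is killed by $u^{n+r-1}-u^n$. For general $A$, Lemma~\ref{isog} gives
maps $i:K\to K^A$ and $t:K^A\to K$, and hence maps of spectral
sequences, with
   $$(\dim_FA)\cdot d_r^A=d_r^A\circ i\circ t=i\circ d_r^F\circ t.$$
So every differential of~\eqref{ss} is killed by a nonzero integer.

We show by induction on $r$ that $d_r^A=0$. By Lemma~\ref{div}, the
source is a $\Q$-vector space if $p\leq0$, and the target is a
$\Q$-vector space if $p\geq1$. In either case a homomorphism killed by
a nonzero integer vanishes. Thus~\eqref{ss} degenerates.

Fix $m\geq1$. The group $K_m(A)$ now has a finite decreasing filtration
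with graded pieces $H^{2n-m}(n)$, $1\leq n\leq m$. Let $n_0$ be the
weight for which $2n_0-m\in\{1,2\}$, and put $H=H^{2n_0-m}(n_0)$. The
pieces of weight greater than $n_0$ are divisible by Lemma~\ref{div}.
So the corresponding step $I_A$ of the filtration is the direct sum of
these pieces, and it is a direct summand of $K_m(A)$. There remains an
extension
   $$0\to H\to K_m(A)/I_A\to V_A\to0,$$
in which $V_A$ is a $\Q$-vector space isomorphic to the sum of the
pieces of weight less than $n_0$. Let $e_A\in\Ext^1(V_A,H)$ be its
class.

For $A=F$, the operation $\psi^u$ acts on this extension, and on $H$ it
acts by $u^{n_0}$. Hence $(\psi^u-u^{n_0})^*e_F=0$. The operator
$\psi^u-u^{n_0}$ is invertible on $V_F$, so $e_F=0$. For general $A$,
the map $i$ gives a morphism from the extension for $F$ to the
extension for $A$. It induces an isomorphism $V_F\to V_A$, because $ti$
and $it$ are invertible on $\Q$-vector spaces. From $i^*e_A=i_*e_F=0$ we
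get $e_A=0$.

This proves the first isomorphism in (a). The second is the case $A=F$
of the first.
\end{proof}

\begin{cor}\label{imaginary}
Let $A$ be a central simple algebra over a totally imaginary number
field $F$. Then there are canonical isomorphisms of integral $K$-groups
$K_m(A)\cong K_m(F)$ for all $m\geq1$.
\end{cor}

\begin{proof}
We have $\cd_\ell F=2$ for every prime $\ell$. By Theorem~\ref{main},
the map~\eqref{nrd} is therefore an isomorphism integrally for all
$n\geq1$. For such $n$ the integral groups $H^p(F,\Z(n))$ vanish unless
$p=1$ or $2$ (see~\cite{K}). So the integral form of~\eqref{ss}
identifies $K_{2n-1}(A)$ with $H^1(F,\Z(n))$ for $n\geq1$, and
$K_{2n-2}(A)$ with $H^2(F,\Z(n))$ for $n\geq2$. The same holds with $F$
in place of $A$.
\end{proof}

\section{\'Etale descent for noncommutative algebras}

For a spectrum $S$, put $S^\et/\ell^\nu=(L_{K(1)}S)/\ell^\nu$. This is an
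exact functor of $S$, and it commutes with filtered colimits. We write
$K_m^\et(A;\Z/\ell^\nu)=\pi_m(K(A)^\et/\ell^\nu)$, and similarly for
$G$-theory.

Two facts are needed. First, if $\cd_\ell F<\infty$, then
$E\mapsto K(A_E)^\et/\ell^\nu$ is a hypercomplete sheaf on the small
\'etale site of $F$. This is Thomason's descent theorem~\cite{T}, in the
form proved for localizing invariants by Clausen and Mathew~\cite{CM}.
Second, for an algebraically closed field $\bar F$, the cone of
$K(\bar F)/\ell^\nu\to K(\bar F)^\et/\ell^\nu$ has homotopy only in
degrees $\leq-2$. This follows from Suslin's computation~\cite{S1}.

\begin{thm}\label{surj}
Let $A$ be a central simple algebra over a field $F$, and let $c\geq2$
be an integer with $\cd_\ell F\leq c$. Then
   $$K_m(A;\Z/\ell^\nu)\to K^\et_m(A;\Z/\ell^\nu)$$
is split surjective for $m\geq2c-3$. If $c=2$, it is an isomorphism for
all $m\geq1$.
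\end{thm}

\begin{proof}
By Lemma~\ref{insep} we may assume that $F$ is perfect. Regard
$T_j=f_jK^A/\ell^\nu$ as a presheaf on the small \'etale site of $F$.
Denote hypercomplete \'etale sheafification by $a$, and let $Q_j$ be the
cone of $T_j(F)\to(aT_j)(F)$.

Let $j\geq c-1$. Theorem~\ref{main}, applied to the finite extensions of
$F$, identifies the presheaf $T_j/T_{j+1}$ with $\Z/\ell^\nu(j)[2j]$. By
Theorem~\ref{rv}, the cone of $Q_{j+1}\to Q_j$ is therefore
   $$\bigl(\tau^{>j}R\Gamma_\et(F,\mu_{\ell^\nu}^{\otimes j})\bigr)[2j].$$
This is zero for $j\geq c$. For $j=c-1$ it is concentrated in
homological degree $c-2$.

The presheaf $T_j$ is $j$-connective and $\cd_\ell F\leq c$, so $Q_j$ is
$(j-c)$-connective. For $j\geq c$ it does not depend on $j$, and hence
it vanishes. It follows that $Q_{c-1}$ is concentrated in degree $c-2$.

Let $\cc L$ be the sheaf $E\mapsto K(A_E)^\et/\ell^\nu$. The map
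$T_{c-1}\to\cc L$ factors through $aT_{c-1}$. Over $\bar F$ the layers
of the tower are $\Z/\ell^\nu[2j]$, so $(T_0/T_{c-1})(\bar F)$ has
homotopy in degrees $\leq2c-4$. Together with Suslin's computation, this
shows that the stalk of the cone of $aT_{c-1}\to\cc L$ has homotopy in
degrees $\leq2c-4$. This cone is a hypercomplete sheaf, so the same is
true of its sections over $F$.

Since $c-2\leq2c-4$, the cone of $T_{c-1}(F)\to\cc L(F)$ has homotopy in
degrees $\leq2c-4$. Therefore the composite
   $$\pi_mT_{c-1}(F)\to K_m(A;\Z/\ell^\nu)\to K_m^\et(A;\Z/\ell^\nu)$$
is bijective for $m\geq2c-3$, which gives the first assertion. If
$c=2$, then $(T_0/T_1)(F)=K_0(A)/\ell^\nu$ is concentrated in degree
zero. So the left arrow is also bijective for $m\geq1$.
\end{proof}

For a coherent algebra $\Lambda$ over a noetherian scheme, let
$G(\Lambda)$ be the $K$-theory of the category of coherent
$\Lambda$-modules. If $\Lambda$ is a regular ring, this is $K(\Lambda)$.

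\begin{thm}\label{ql}
Let $X$ be a noetherian scheme of finite dimension on which $\ell$ is
invertible. Suppose that all residue fields of $X$ have $\cd_\ell\leq2$.
Then for every coherent $\cc O_X$-algebra $\Lambda$ the map
   $$G_m(\Lambda;\Z/\ell^\nu)\to G_m^\et(\Lambda;\Z/\ell^\nu)$$
is bijective for $m\geq2$ and injective for $m=1$.
\end{thm}

\begin{proof}
Consider the spectra $S$ for which the cone of
$S/\ell^\nu\to S^\et/\ell^\nu$ has homotopy only in degrees $\leq1$. They
form a class closed under direct sums and extensions. By
Theorem~\ref{surj}, it contains the $K$-theory of every central simple
algebra over a field with $\cd_\ell\leq2$.

Filter coherent $\Lambda$-modules by codimension of support. By
Quillen's localization and d\'evissage theorems~\cite{Q}, this gives a
finite filtration of $G(\Lambda)$. Its graded pieces are direct sums of
spectra $K(\bar\Lambda_x)$ with $x\in X$, where $\bar\Lambda_x$ is the
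quotient of $\Lambda\otimes k(x)$ by its radical. Each $\bar\Lambda_x$
is a product of central simple algebras over finite extensions of
$k(x)$. So $G(\Lambda)$ lies in the class.
\end{proof}

The theorem applies to all Azumaya algebras and all orders on surfaces
over a separably closed field. Taking $\Lambda$ to be a crossed product,
it applies to the equivariant $G$-theory of any finite group acting on a
quasi-projective surface over such a field. It also covers finite
algebras over $\cc O_F[1/\ell]$ for a number field $F$, provided that
$\ell$ is odd or $F$ is totally imaginary.

\section{Number fields with real places}

A number field with a real place has infinite cohomological dimension
at $2$. The argument of Section~\ref{conn} still applies once the
contribution of the orderings has been removed. In this section
$\ell=2$, and all fields have finite transcendence degree over $\Q$.

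The unit $-1$ defines a morphism $\rho:\Z\to\G$. Put
   $$\Gamma_\infty(E,N)=\colim_\rho\Gamma_n(E,N),\qquad
     \Gamma'_n(E,N)=\mathrm{fibre}\bigl(\Gamma_n(E,N)\to\Gamma_\infty(E,N)\bigr).$$
Call a pair $(E,n)$ {\it real admissible} if
$n\geq\mathrm{trdeg}(E/\Q)+1$.

\begin{lem}\label{quat}
Let $D$ be a quaternion algebra over $k$, and let $(E,n)$ be real
admissible with $E\supset k$. Let $X_D$ be the space of orderings of $E$
at which $D$ does not split. Then $\Gamma_n(E,B_D)$ is the group
$C(X_D,\Z/2)$ of continuous functions, placed in degree zero, and
$\Gamma'_n(E,B_D)=0$.
\end{lem}

\begin{proof}
By Theorem~\ref{kl}(b), the complex $\Gamma_n(E,B_D)$ is concentrated in
degree zero. Recall that $B_D=H_0C$ in the notation of the proof of
Proposition~\ref{step}. So the homology of $\Gamma_n(E,B_D)$ is the
quotient of $K_n^M(E)$ by the norms from the closed points of the conic
of $D$. By the exact sequence of Orlov--Vishik--Voevodsky~\cite{OVV},
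cup product with $[D]$ identifies this quotient with
   $$[D]\cup H^n_\et(E,\Z/2)\subset H^{n+2}_\et(E,\Z/2).$$

Let $X_E$ be the space of all orderings of $E$, and consider the
signature maps $H^q_\et(E,\Z/2)\to C(X_E,\Z/2)$. Put
$d=\mathrm{trdeg}(E/\Q)$. The signature is injective for
$q>\cd_2E(\sqrt{-1})$ by~\cite{Sch}, and hence for $q\geq d+3$. It is
surjective for $q\geq d+1$, because the stability index of $E$ is at
most $d+1$ by Br\"ocker~\cite{Br}.

The signature of $[D]$ is the characteristic function of $X_D$. Since
$n\geq d+1$, the group above is therefore $C(X_D,\Z/2)$. Under these
identifications $\rho$ acts as the identity, so $\Gamma'_n(E,B_D)=0$.
\end{proof}

\begin{thm}\label{real}
Let $A$ be a central simple algebra over a number field $F$, and let $r$
be the number of real places at which $A$ does not split. For every
$n\geq1$, the integral reduced norm $H^p(F,\Z_A(n))\to H^p(F,\Z(n))$ is
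bijective for $p\ne n$, and there is an exact sequence
   $$0\to H^n(F,\Z_A(n))\to K_n^M(F)\to(\Z/2)^r\to0.$$
\end{thm}

\begin{proof}
At odd primes this is Theorem~\ref{main}, so we work at $2$. Define $h'$
in the same way as $h$, using $\Gamma'_n$ and real admissible pairs.

The functors $\Gamma'_n$ satisfy ($\Gamma$1), ($\Gamma$3) and
($\Gamma$4). They send connective motives to $(-1)$-connective
complexes, so $h'(N)\ne-\infty$ for connective $N$. Lemma~\ref{filtr}
holds for them, because the filtration there is natural in $N$. Real
admissible pairs satisfy (Adm), and Lemma~\ref{quat} takes the place of
Lemma~\ref{prime}. Nothing else about $\Gamma_n$ or about admissible
pairs was used in the proofs of Propositions~\ref{tensor}
and~\ref{step} and of Theorem~\ref{vanish}. So these statements hold
for $h'$.

Taking $N=B_A$, we obtain $\Gamma_n(F,B_A)\simeq\Gamma_\infty(F,B_A)$ for
all $n\geq1$. By Bachmann's theorem~\cite{Ba}, motivic spectra over $F$
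on which $\rho$ is invertible are equivalent to sheaves of spectra on
the space of orderings of $F$. The stalks are the values at the real
closures $F_\xi$. There are finitely many orderings, and hence
   $$\Gamma_\infty(F,B_A)\simeq\bigoplus_\xi\Gamma_\infty(F_\xi,B_A).$$
Over $F_\xi$ the algebra $A$ is either split or equivalent to the
quaternion division algebra. In the first case the summand is zero. In
the second it is $\Z/2$ in degree zero, by Lemma~\ref{quat}. Thus
$\Gamma_n(F,B_A)$ is $(\Z/2)^r$ in degree zero. The theorem follows from
the long exact sequence of $\Z_A\to\Z\to B_A$.
\end{proof}

In particular, $H^p(F,\Z_A(1))=0$ for $p\leq0$, so that
$K_2(A)=H^2(F,\Z_A(2))$. The case $n=2$ of the theorem is then the exact
sequence
   $$0\to K_2(A)\to K_2(F)\to(\Z/2)^r\to0$$
predicted by Merkurjev and Suslin. This gives another proof of
Matsukawa's theorem~\cite{Ma} for number fields.

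\appendix\section{Auxiliary facts on algebras and fields}

The following three lemmas are standard. We include proofs for
convenience.

\begin{lem}\label{isog}
Let $i:K\to K^A$ and $t:K^A\to K$ be extension and restriction of
scalars. Then $ti$ and $it$ are both multiplication by $N=\dim_kA$.
\end{lem}

\begin{proof}
This is clear for $ti$. The map $it$ is given by the $A$-bimodule
$A\otimes_kA$. The algebra $A\otimes A^{\mathrm{op}}$ is a matrix algebra
with simple module $A$, so this bimodule is a direct sum of $N$ copies
of $A$.
\end{proof}

\begin{lem}\label{insep}
If $F'/F$ is purely inseparable and $A$ is a central simple
$F$-algebra, then $K(A)\to K(A_{F'})$ is an $\ell$-local equivalence.
\end{lem}

\begin{proof}
We may assume that $F'/F$ has finite degree $q$, which is prime to
$\ell$. Extension of scalars followed by restriction is multiplication
by $q$. The other composite is given by the bimodule
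$A\otimes_FF'\otimes_FF'$. The ring $F'\otimes_FF'$ is local of length
$q$ with residue field $F'$. So this bimodule has a filtration with $q$
quotients isomorphic to $A_{F'}$. By additivity the second composite is
multiplication by $q$ as well.
\end{proof}

\begin{lem}\label{div}
Suppose that $\cd_\ell F\leq2$ and $n\geq1$. Then $H^p(F,\Z(n))$ is
divisible for $p=3$, and it is a $\Q$-vector space for $p\leq0$ and for
$p\geq4$.
\end{lem}

\begin{proof}
By Theorem~\ref{rv}, $H^p(F,\Z/\ell(n))=0$ unless $0\leq p\leq2$. The
coefficient sequence then gives everything except the divisibility of
the torsion-free group $H^0(F,\Z(n))$.

This last property holds over every field, and it suffices to check it
over a finitely generated field $F_0$. The group $H^0(F_0,\Z(n))$ is
torsion-free. The divisible group $H^0(F_0,\Z(n))\otimes\Q/\Z$ embeds in
$H^0_\et(F_0,\Q_\ell/\Z_\ell(n))$, which is finite because the
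cyclotomic character of $F_0$ has infinite image. So it vanishes, and
$H^0(F_0,\Z(n))$ is divisible.
\end{proof}

\end{document}
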